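\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\hol}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[K\"ahler structures on projective bundles]{Projective bundles over curves and their K\"ahler structures: a Hirzebruch--Kodaira theorem for $\PP^1\times\PP^{n-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
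\maketitle

{\bf ABSTRACT.}
We prove that, for every $n\geq 3$, a compact K\"ahler manifold homeomorphic to $\PP^1\times\PP^{n-1}$ is a projective bundle over $\PP^1$ or over $\PP^{n-1}$. In particular it is not of general type. For $n=2$ this is Hirzebruch's problem on simply connected fake quadrics.

More generally, we determine the K\"ahler structures on the topological manifold underlying any $\PP^{n-1}$-bundle over a curve, except that one numerical possibility remains open for one topological type in each even dimension. The main tool is a Miyaoka--Yau inequality along a prime divisor with arbitrary singularities.

\section*{Introduction}

A compact K\"ahler manifold homeomorphic to $\PP^n$ is biholomorphic to $\PP^n$. Hirzebruch and Kodaira \cite{HK} proved this for odd $n$, under a smoothness assumption on the homeomorphism which became unnecessary after \cite{Nov}. For even $n$ they could not rule out an ample canonical class, and this was done twenty years later by Yau \cite{Yau1}. Brieskorn's characterization of quadrics \cite{Br1} leaves a similar case of general type open in even dimension.

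The simplest manifolds with $b_2=2$ are the $\PP^{n-1}$-bundles over $\PP^1$. Brieskorn studied their diffeomorphism types and their deformations in \cite{Br2}, and it is natural to ask for all the K\"ahler manifolds homeomorphic to one of them.

For $n=2$ this is Hirzebruch's question whether a fake quadric can be simply connected. To our knowledge it is open, although fake quadrics with finite fundamental group have now been found \cite{BR}. The case of $\PP^1\times\PP^2$ was settled by Campana and Peternell \cite{CP1} by means of Mori theory; see \cite{CP2} and \cite{LP} for further results in low dimension. We know of no earlier answer in arbitrary dimension.

Our first result is the following.

\begin{theo}\label{main}
Let $n\geq 3$, and let $X$ be a compact K\"ahler manifold homeomorphic to $\PP^1\times\PP^{n-1}$. Then one of the following holds:
\begin{enumerate}
\item $X\cong\PP(\hol_{\PP^1}(a_1)\oplus\dots\oplus\hol_{\PP^1}(a_n))$, with $\sum a_i=0$;
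\item $X\cong\PP(\sU)$, where $\sU$ is a vector bundle of rank two on $\PP^{n-1}$ with $c_1(\sU)=c_2(\sU)=0$.
\end{enumerate}
In particular $X$ is rational.
\end{theo}

The manifolds in (1) are diffeomorphic to the product, and so are those in (2) for which $\sU$ is topologically trivial. Case (2) cannot be omitted, since $\PP^2$ carries indecomposable bundles of this kind.

Theorem \ref{main} is a special case of a statement about arbitrary projective bundles over curves.

\begin{theo}\label{general}
Let $\sV$ be a vector bundle of rank $n\geq3$ and degree $d$ on a smooth projective curve of genus $g$, and let $X$ be a compact K\"ahler manifold homeomorphic to $\PP(\sV)$. Then one of the following holds:
\begin{enumerate}
\item $X\cong\PP(\sV')$, where $\sV'$ has rank $n$ and degree $\pm d$ on a curve of genus $g$;
\item $g=0$, $d\equiv0 \bmod n$, and $X$ is as in (2) of Theorem \ref{main};
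\item $g=0$, $n$ is even, $d\equiv\pm1\bmod n$, and $X$ is minimal of general type with $K_X^n=2(n+2)^{n-1}$.
\end{enumerate}
\end{theo}

We know no example of (3), and we have not been able to exclude it. It concerns only the topological type of the blow up of $\PP^n$ along $\PP^{n-2}$, for $n$ even.

The difficulty in both theorems is to exclude manifolds of general type. For $n$ even, the Riemann--Roch theorem allows $X$ to have the canonical class of a product of a curve with a ball quotient. Yau's inequality is strict for such a class, so the argument used for $\PP^n$ gives nothing.

We proceed in two stages. Let $F$ be the class on $X$ which corresponds to a fibre. If $F$ is nef, we let the polarization tend to $F$. Simpson's Higgs bundle $\Omega^1_X\oplus\hol_X$ then becomes unstable, and the destabilizing subsheaf gives a representation which $\pi_1(X)$ does not have. It is here that $n\geq3$ is essential. If $F$ is not nef, we find a prime divisor with negative self-intersection, and we exclude it by the next inequality.

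\begin{theo}\label{ineq}
Let $X$ be a projective manifold of dimension $n\geq2$ with $K:=K_X$ nef and big, and let $E\subset X$ be a prime divisor. Let $0<s<1$ and $u\geq0$ be rational numbers with $(s+u)\,E\cdot K^{n-1}<K^n/n$, and set
$$Q(s,u):=(s+u)^2+(n+1)(2s-s^2-u^2).$$
Then
$$\big(2(n+1)c_2(X)-nK^2+2(s+u)\,K\cdot E+Q(s,u)\,E^2\big)\cdot K^{n-2}\geq0 .$$
\end{theo}

For a smooth curve on a surface and $u=0$ this is Miyaoka's orbibundle inequality \cite{Mi}, from which we take the idea of adjoining $df/f^s$ to the cotangent bundle. Inequalities for log canonical pairs in any dimension are due to Guenancia and Taji \cite{GT}. We have no control on the singularities of $E$, and in Theorem \ref{ineq} a bound on the degree takes the place of log canonicity. The use of Higgs bundles for such inequalities goes back to Simpson \cite{Si1}; see also \cite{GKPT}.

Section one contains the proof of Theorem \ref{ineq}. In section two we list the possible canonical classes of $X$, following the method of Hirzebruch and Kodaira. Section three treats the case where $K_X$ is not nef. Section four treats the nef case and completes the proofs of Theorems \ref{main} and \ref{general}.

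\section{A Miyaoka--Yau inequality along a singular divisor}

For a torsion free sheaf $\sE$ of rank $r$ we set
$$\Delta(\sE):=2rc_2(\sE)-(r-1)c_1(\sE)^2=c_1(\sE)^2-2r\ch_2(\sE).$$
Note that $2\ch_2(\Omega^1_X)$ is the Pontryagin class $p_1(X)$.

We shall use the following results of Simpson: see \cite[Theorem 1, Proposition 3.4]{Si1} and \cite[Section 1, Lemma 3.7]{Si2}, and also \cite{GKPT} for the restriction theorem.

\begin{theo}\label{simpson}
Let $(\sE,\theta)$ be a reflexive Higgs sheaf on a projective manifold of dimension $n\geq 2$, stable with respect to an ample class $H$. Let $S$ be a general complete intersection surface of divisors in suitable large multiples of $H$. Then $\sE|_S$ is a stable Higgs bundle, and
$$\Delta(\sE)\cdot H^{n-2}\geq0.$$
If equality holds, then $(\mathcal End(\sE|_S),\ad\theta)$ is the Higgs bundle associated with a semisimple representation of $\pi_1(S)$.

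The passage from semisimple representations to Higgs bundles commutes with pull back by morphisms of projective manifolds.
\end{theo}

The next lemma is a variant of Enoki's semistability argument \cite{En}.

\begin{lemma}\label{slope}
Let $\psi\colon X'\to X$ be a surjective morphism between projective manifolds of dimension $n$. Let $H$ be a class on $X$ such that $H$ and $H-K_X$ are nef. Then every subsheaf $\sG\subset\psi^*\Omega^1_X$ of rank $q$ satisfies
$$c_1(\sG)\cdot(\psi^*H)^{n-1}\leq\frac qn\,(\psi^*H)^n .$$
\end{lemma}

\begin{proof}
By continuity we may assume that $H$ and $H-K_X$ are ample. Choose a K\"ahler form $\eta$ in the class $H-K_X$. By the Aubin--Yau theorem \cite{Yau2} there is a K\"ahler form $\omega$ in the class $H$ whose Ricci form, normalized to represent $c_1(X)$, equals $-\omega+\eta$. Hence the curvature $\Theta$ of $\Omega^q_X$ satisfies
$$\tfrac{i}{2\pi}\Theta\wedge\omega^{n-1}\leq\tfrac qn\,\omega^n\cdot\mathrm{Id}.$$

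Choose a metric $h$ on $M:=\det\sG$, and let $\sigma\neq0$ be the natural section of $M^{-1}\otimes\psi^*\Omega^q_X$. For $\delta>0$ we have
$$\tfrac{i}{2\pi}\partial\bar\partial\log(|\sigma|^2+\delta)\geq
\frac{|\sigma|^2c_1(M,h)-\langle\frac{i}{2\pi}\psi^*\Theta\,\sigma,\sigma\rangle}{|\sigma|^2+\delta}.$$
Multiply by $\psi^*\omega^{n-1}$, integrate, and let $\delta\to0$.
\end{proof}

Let $\sW\subset\Omega^1_X$ be a reflexive subsheaf of rank $w$, and let $D$ be an effective divisor, possibly zero, with canonical section $1_D$. We give $\sW\oplus\hol_X(D)$ the Higgs field
$$\theta(a,b):=(0,1_D)\otimes a .$$

\begin{lemma}\label{stable}
Let $\gamma,\gamma_1,\dots,\gamma_k$ be products of $n-1$ nef classes on a projective $n$-fold $X$. Let $H_\nu$ be a sequence of ample classes such that a positive multiple of $H_\nu^{n-1}$ equals $\gamma+\sum_i\epsilon_{\nu,i}\gamma_i$, where $\epsilon_{\nu,i}\geq0$ and $\epsilon_{\nu,i}\to0$.

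Assume that there is $\delta>0$ such that
$$\frac{(c_1(\sG)+D)\cdot\gamma}{q+1}\leq\frac{(c_1(\sW)+D)\cdot\gamma}{w+1}-\delta$$
for all subsheaves $\sG\subset\sW$ of rank $q$ with $0\leq q<w$. Then the Higgs sheaf $\sW\oplus\hol_X(D)$ is $H_\nu$-stable for $\nu\gg0$.
\end{lemma}

\begin{proof}
Let $\sS\neq0$ be a $\theta$-invariant subsheaf of rank at most $w$, and let $\sG$ be its image in $\sW$. We claim that $\sS\cap\hol_X(D)\neq0$. This is clear if $\sG=0$. Otherwise take a local section $(a,b)$ of $\sS$ with $a\neq0$, and contract $\theta(a,b)$ with a vector field on which $a$ does not vanish.

Thus $\sS$ has rank $q+1$, where $q$ is the rank of $\sG$, and $c_1(\sS)\cdot\gamma\leq(c_1(\sG)+D)\cdot\gamma$. So the $\gamma$-slope of $\sS$ is smaller than that of $\sW\oplus\hol_X(D)$ by at least $\delta$.

Since $\sW\oplus\hol_X(D)$ embeds in a sum of copies of a line bundle, the numbers $c_1(\sS)\cdot\gamma_i$ are bounded above independently of $\sS$. The lemma follows.
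\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]\

{\bf Step 1: the bundle $\sW$.}
Choose $N>0$ such that $Ns$ and $Nu$ are integers. Adjoin to the function field of $X$ the $N$-th roots of finitely many local equations of $E$ whose domains cover $X$. We obtain a generically finite morphism $\psi\colon X'\to X$ from a projective manifold, on which $\psi^*E$ is $N$ times an effective divisor. We omit $\psi^*$ from the notation for divisors, and divide all intersection numbers on $X'$ by $\deg\psi$. Thus $sE$ and $uE$ are integral divisors on $X'$.

Consider the twisted jet bundle $\sP:=J^1(\hol_X(E))\otimes\hol_X(-E)$, which is an extension
$$0\to\Omega^1_X\to\sP\to\hol_X\to0 .$$
A local equation $f$ of $E$ identifies $\sP$ with $\Omega^1_X\oplus\hol_X$. The jet of the section $1_E$ gives a map $j\colon\hol_X(-E)\to\sP$, which sends the local generator to $(df,f)$. Outside $E$ there is a unique retraction $\rho\colon\sP\to\Omega^1_X$ with $\rho\circ j=0$, namely
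$$\rho(a,h)=a-h\,\frac{df}f .$$

Let $\sP_s\subset\psi^*\sP$ be the inverse image of $\hol_{X'}(-(1-s)E)\subset\hol_{X'}$. It is a vector bundle of rank $n+1$, and $\psi^*j$ factors through it. After blowing up $X'$ we may assume that the zero scheme of $\hol_{X'}(-E)\to\sP_s$ is a divisor $Z$. Its image lies in the singular locus of $E$, so $\psi_*Z=0$.

Locally on $X'$ we have $f=z^N$, and the form $z^{N(1-s)}\,dz/z$ is regular because $s<1$. Therefore $\rho$ defines a homomorphism $\sP_s\to\Omega^1_{X'}$. Let $\sW$ be its image. The kernel is saturated of rank one and contains the image of $j$, so it is the subbundle $\hol_{X'}(Z-E)$. Hence $\sW$ is a vector bundle, $\psi^*\Omega^1_X\subset\sW\subset\Omega^1_{X'}$, and
\begin{equation}\label{chW}
\ch(\sW)=\psi^*\ch(\Omega^1_X)+e^{-(1-s)E}-e^{Z-E}.
\end{equation}
In particular $c_1(\sW)=K+sE-Z$.

{\bf Step 2: stability.}
We take degrees with respect to $\gamma:=K^{n-1}$. Set $\mu:=K^n/n$ and $\tau:=(s+u)\deg E$, so that $\tau<\mu$.

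The torsion sheaf $\sW/\psi^*\Omega^1_X$ has degree $s\deg E$. Let $\sG\subset\sW$ have rank $q$. Applying Lemma \ref{slope} to $\sG\cap\psi^*\Omega^1_X$ we get $\deg\sG\leq q\mu+s\deg E$, whence
$$\frac{\deg\sG+u\deg E}{q+1}\leq\frac{q\mu+\tau}{q+1}.$$
The right hand side is strictly increasing in $q$. For $q=n$ it is the slope of
$$\sE:=\sW\oplus\hol_{X'}(uE).$$
By Lemma \ref{stable}, the Higgs bundle $\sE$ is stable with respect to $K+\frac1\nu A$, for $A$ ample on $X'$ and $\nu\gg0$. In the limit, Theorem \ref{simpson} gives $\Delta(\sE)\cdot K^{n-2}\geq0$.

{\bf Step 3: the discriminant.}
By (\ref{chW}) we have
\begin{align*}
c_1(\sE)&=K+(s+u)E-Z,\\
2\ch_2(\sE)&=p_1(X)-(2s-s^2-u^2)E^2+2E\cdot Z-Z^2 .
\end{align*}
The numbers $Z\cdot K^{n-1}$ and $Z\cdot E\cdot K^{n-2}$ vanish, and
$$K^2-(n+1)p_1(X)=2(n+1)c_2(X)-nK^2.$$
So $\Delta(\sE)\cdot K^{n-2}$ is the left hand side of the asserted inequality plus $(n+2)\,Z^2\cdot K^{n-2}$. The last term is $\leq0$ by the Hodge index theorem, because $K$ is nef and big and $Z\cdot K^{n-1}=0$.
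\end{proof}

\section{The canonical class of a manifold homeomorphic to $\PP(\sV)$}

From now on $X$ and $\sV$ are as in Theorem \ref{general}, and $B$ is the base curve of $\sV$.

Let $x$ be the tautological class of $\PP(\sV)$, let $F$ be the class of a fibre, and set $y:=x-\frac dnF$. Then $H^2(\PP(\sV),\ZZ)=\ZZ x\oplus\ZZ F$, and
\begin{equation}\label{ring}
F^2=0,\qquad y^n=0,\qquad y^{n-1}F=1,\qquad p=(1+y^2)^n,
\end{equation}
where $p$ is the total rational Pontryagin class. Moreover
$$c_1(\PP(\sV))=ny+(2-2g)F.$$

We transport these classes to $X$. By Novikov's theorem \cite{Nov}, $p(X)=(1+y^2)^n$. Since $b_2(X)=2$ we have $h^{2,0}(X)=0$, so $X$ is projective of Picard number two.

The $n$-th power of $ay+bF$ vanishes when $ab=0$. Hence the ample cone lies in one of the four open quadrants. We change the signs of $x$, $F$ and $d$, if necessary, so that
\begin{center}
\emph{every ample class is of the form $ay+bF$ with $a,b>0$.}
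\end{center}
Then (\ref{ring}) holds on $X$ with its complex orientation. If $ay+bF$ is an integral class, then $a\in\ZZ$ and $b\in\frac1n\ZZ$.

Write $c_1(X)=\alpha y+\beta F$. Since $w_2$ is a homotopy invariant, there are integers $j,k$ with $c_1(X)=ny+(2-2g)F+2(jx+kF)$. This means that
\begin{equation}\label{ab}
\alpha=n+2j,\qquad \frac{n\beta}2=n(1-g+k)+jd .
\end{equation}

\begin{lemma}\label{rr}
We have $H^p(X,\eta)=0$ for all $p\geq2$ and all $\eta\in\Pic^0(X)$. Moreover
\begin{equation}\label{chi}
1-g=\chi(\hol_X)=\frac\beta2\binom{j+n-1}{n-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\LL$ be the unitary local system of $\eta$. It comes from $B$, and the Leray--Hirsch theorem gives
$$H^*(X,\LL)=\bigoplus_{i<n}x^i\,H^*(B,\LL).$$
So every class of degree $p\geq2$ lies in $x\,H^{p-2}(X,\LL)+F\,H^{p-2}(X,\LL)$. As $x$ and $F$ have type $(1,1)$, the $(0,p)$-part vanishes.

In particular $\chi(\hol_X)=1-g$. The Todd class of $X$ is
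$$e^{c_1(X)/2}\hat A(X)=\Big(1+\frac\beta2F\Big)\,e^{jy}\Big(\frac y{1-e^{-y}}\Big)^n .$$
The coefficient of $y^{n-1}$ in the product of the last two factors is $\chi(\hol_{\PP^{n-1}}(j))$, and (\ref{chi}) follows.
\end{proof}

We recall three classical facts. In the first two, $Y$ is a projective manifold of dimension $m\geq2$ and $h$ is an ample integral class on $Y$.
\begin{itemize}
\item[(A)] If $c_1(Y)=(m+1)h$, then $(Y,h)\cong(\PP^m,\hol(1))$ \cite{KO}.
\item[(B)] If $c_1(Y)=-(m+1)h$ and $p_1(Y)\cdot h^{m-2}=(m+1)h^m$, then equality holds in Yau's inequality and $Y$ is a ball quotient \cite{Yau1}. In particular $Y$ is not simply connected.
\item[(C)] Let $f$ be a surjective equidimensional morphism from a projective manifold to a normal variety, and let $M$ be an $f$-ample line bundle. If the general polarized fibre is $(\PP^r,\hol(1))$, then $f$ is the projective bundle of the vector bundle $f_*M$ \cite[Lemma 2.12]{Fu}.
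\end{itemize}

\begin{lemma}\label{fibration}
Let $f\colon X\to C$ be a fibration onto a curve whose general fibre $\Phi$ satisfies $\chi(\hol_\Phi)=1$. Then $[\Phi]=F$, $\alpha=\pm n$ and $\beta=2-2g$. If $\alpha=n$, then $X$ is as in (1) of Theorem \ref{general}.
\end{lemma}

\begin{proof}
Since $[\Phi]^2=0$ and $n\geq3$, we have $[\Phi]=mF$ for a positive integer $m$. The normal bundle of $\Phi$ is trivial, so the computation above gives
$$1=\chi(\hol_\Phi)=m\binom{j+n-1}{n-1}.$$
Hence $m=1$ and $j\in\{0,-n\}$, and (\ref{chi}) gives $\beta=2-2g$.

The class $x$ is $f$-ample. If $\alpha=n$, then (A) and (C) show that $X=\PP(\sV')$, with $\deg\sV'=x^n=d$. The genus of $C$ is $b_1(X)/2=g$.
\end{proof}

\begin{prop}\label{list}\
\begin{enumerate}
\item If $g=0$, then $(\alpha,\beta)$ is one of
$$(n,2),\quad \Big(n+2,\frac2n\Big),\quad \big(-n,(-1)^{n-1}2\big),\quad \Big(-n-2,(-1)^{n-1}\frac2n\Big).$$
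In the second and in the fourth case $d\equiv\pm1\bmod n$.
\item If $g\geq1$, there is a fibration $f\colon X\to C$ onto a curve, with fibre class $F$, which induces an isomorphism of fundamental groups. Either $X$ is as in (1) of Theorem \ref{general}, or $K_X=ny+(2g-2)F$ and $K_X$ is nef.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (\ref{ab}) the number $n\beta/2$ is an integer. So by (\ref{chi}) the binomial coefficient is a nonzero divisor of $n$. This forces $j\in\{0,1,-n,-n-1\}$, and (\ref{chi}) then gives $\beta$. The congruence follows from (\ref{ab}).

(2) Since $h^{2,0}(X)=0$, the Albanese map is a fibration $f\colon X\to C$ onto a smooth curve of genus $g$. The map $\pi_1(X)\to\pi_1(C)$ is a surjection between isomorphic Hopfian groups, so it is an isomorphism.

Let $q\leq n-2$ and $\eta\in\Pic^0(C)$. The Leray spectral sequence shows that $H^0(C,R^qf_*\omega_X\otimes\eta)$ is a quotient of $H^q(X,\omega_X\otimes f^*\eta)$. This group vanishes by Serre duality and Lemma \ref{rr}. On the other hand $R^qf_*\omega_X$ is a generic vanishing sheaf on the Albanese variety, and a nonzero such sheaf has a section after twisting by some $\eta$ \cite{Ha}. Hence $R^qf_*\omega_X=0$ for all $q\leq n-2$.

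It follows that $\chi(\hol_\Phi)=1$, and Lemma \ref{fibration} applies. If $\alpha=-n$, then $K_X=ny+(2g-2)F$ is $f$-ample. Every rational curve lies in a fibre, so $K_X$ is nef by the cone theorem.
\end{proof}

\section{Extremal contractions}

In this section we prove the following.

\begin{prop}\label{notnef}
If $g=0$ and $K_X$ is not nef, then $X$ is as in (1) or (2) of Theorem \ref{general}.
\end{prop}

\begin{proof}
Let $\varphi\colon X\to Y$ be the contraction of a $K_X$-negative extremal ray $R$. Let $H$ be the pull back of an ample generator of $\Pic(Y)\cong\ZZ$.

{\bf Step 1: the type of $\varphi$.}
If $F\cdot R=0$, then $H$ is proportional to $F$, so $Y$ is a curve. The general fibre is Fano. Hence it has $\chi(\hol)=1$, and $\alpha>0$. We conclude by Lemma \ref{fibration}.

Assume now that $F\cdot R\neq0$. Then $F$ and $H$ span $H^2(X,\QQ)$, so on each fibre of $\varphi$ an ample class restricts to a multiple of $F$. Since $F^2=0$, all fibres have dimension at most one. By the theorem of Ando and Wi\'sniewski (\cite{An}, \cite[Theorem 1.2]{Wi}), $Y$ is smooth, and $\varphi$ is either a conic bundle or the blow up of a submanifold of codimension two. In both cases $Y$ is simply connected.

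{\bf Step 2: conic bundles.}
Here $H^n=0$, so $H$ is a positive multiple of $y$. Let $\ell$ be a general fibre, and set $m:=F\cdot\ell>0$. Then $\beta m=2$, so by Proposition \ref{list}
$$(\beta,m)=(2,1)\quad\text{or}\quad(\beta,m)=(2/n,n).$$
In the second case $x\cdot\ell=d$ is prime to $n$. So in both cases there is an integral class $\xi$ with $\xi\cdot\ell=1$. By (C) we have $X=\PP(\sU)$, with tautological class $\xi$.

Write $F=m\xi-\varphi^*\lambda$. Comparing $F^2=0$ with the relation
$$\xi^2-\varphi^*c_1(\sU)\,\xi+\varphi^*c_2(\sU)=0$$
gives $2\lambda=mc_1(\sU)$. Thus $2F$ is divisible by $m$. As $F$ is primitive and $n\geq3$, we get $m=1$, $\beta=2$ and $\alpha=\pm n$. We may now take $\xi=F$, and then $c_1(\sU)=c_2(\sU)=0$.

The number $x\cdot\ell=d/n$ is an integer. Hence $y=\varphi^*h$ for an ample integral class $h$. The relative tangent bundle has class $2F$, so
$$c_1(Y)=\pm nh,\qquad p_1(Y)=nh^2 .$$
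By (A) and (B) we have $Y\cong\PP^{n-1}$, and we are in case (2).

{\bf Step 3: blow ups.}
Let $Z\subset Y$ be the centre, $E$ the exceptional divisor, and $\ell$ a nontrivial fibre. Write
$$F=aH-bE,\qquad H=uy+vF,$$
where $a,b$ are coprime integers and $u$ is a positive integer.

The index of $\ZZ H+\ZZ F$ in $H^2(X,\ZZ)$ can be computed in the basis $H,E$ and in the basis $x,F$. This gives $b=\epsilon u$ with $\epsilon=\pm1$. Moreover
$$aH^n=F\cdot H^{n-1}=u^{n-1}.$$
Since $a$ is prime to $u$, we get $a=1$. Then $u^{n-1}=H^n=nu^{n-1}v$, so $v=1/n$ and
$$E=\epsilon\Big(y-\frac{n-1}{nu}F\Big).$$
As $E$ is an integral class, $u$ divides $n-1$.

We have $F\cdot\ell=\epsilon u$ and $y\cdot\ell=-\epsilon/n$. So the equation $c_1(X)\cdot\ell=1$ reads
$$\beta u-\frac\alpha n=\epsilon .$$
We compare this with Proposition \ref{list}. The equation has no solution if $\alpha\beta<0$. If $\alpha\beta>0$ it gives $|2u-1|=1$ or $|2u-n-2|=n$. Since $u\leq n-1$, we get $u=1$, and $(\alpha,\epsilon)$ is one of
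$$(n,1),\quad(n+2,-1),\quad(-n,-1),\quad(-n-2,1).$$
Therefore $H^n=1$ and $c_1(Y)=(\alpha+\epsilon)H=\pm(n+1)H$. From $\varphi_*(F^2)=0$ we obtain $[Z]=H^2$.

Restrict to a general complete intersection surface in $Y$. Blowing up a point of a surface lowers $p_1$ by $3$, so
$$p_1(Y)\cdot H^{n-2}=p_1(X)\cdot H^{n-2}+3\,Z\cdot H^{n-2}=(n-2)+3=n+1.$$
By (A) and (B) we have $Y\cong\PP^n$, and $Z$ is a linear subspace. Projection from $Z$ makes $X$ a $\PP^{n-1}$-bundle over $\PP^1$, and Lemma \ref{fibration} puts us in case (1).
\end{proof}

\section{Minimal models and the proof of the main theorems}

We first show that the fibre class is nef, although for $g=0$ no fibration is known to exist.

\begin{prop}\label{Fnef}
If $K_X=ny+2F$ and $K_X$ is nef, then $F$ is nef.
\end{prop}

\begin{proof}
For a divisor $E$, let $a(E)\in\ZZ$ be the coefficient of $y$ in its class.

{\bf Step 1: $a(E)\geq0$ for every prime divisor $E$.}
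Set $L:=K_X/n=y+\frac2nF$. By (\ref{ring}) we have
$$L^n=2,\qquad F\cdot L^{n-1}=1,\qquad p_1(X)\cdot L^{n-2}=2(n-2).$$
Thus $K_X$ is big, and
$$\big(2(n+1)c_2(X)-nK_X^2\big)\cdot L^{n-2}=2n^2-2(n+1)(n-2)=2n+4 .$$

Assume that a prime divisor has class $E=-aL+bF$ with $a\geq1$. Then
$$e:=E\cdot L^{n-1}=b-2a\geq0,\qquad E^2\cdot L^{n-2}=-2a(a+e)\leq-2(1+e).$$
By Theorem \ref{ineq} and continuity,
\begin{equation}\label{test}
0\leq2n+4+2n(s+u)e-2(1+e)\,Q(s,u)
\end{equation}
whenever $0<s\leq1$, $u\geq0$, $(s+u)e\leq2$ and $Q(s,u)\geq0$. We distinguish three cases.
\begin{itemize}
\item If $e=0$, take $(s,u)=(1,\frac1n)$. Then $Q=n+2+\frac1n$, and the right hand side of (\ref{test}) equals $-\frac2n$.
\item If $0<e\leq2$, take $(s,u)=(1,0)$. Then $Q=n+2$, and the right hand side equals $-4e$.
\item If $e>2$, take $(s,u)=(\frac2e,0)$. Then $Q=\frac4e(n+1-\frac ne)$, and the right hand side equals $-2n-4-\frac8e+\frac{8n}{e^2}$.
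\end{itemize}
Each of these values is negative, a contradiction.

{\bf Step 2: $F$ is pseudoeffective.}
By \cite{BDPP} it suffices to show that $\psi^*F\cdot A_1\cdots A_{n-1}>0$ for every birational morphism $\psi\colon X'\to X$ from a projective manifold and all ample rational classes $A_i$ on $X'$.

This number is never zero. Otherwise, since $F^2=0$, the Hodge index theorem would show that $\psi^*F$ is numerically trivial on a general surface cut out by multiples of $A_2,\dots,A_{n-1}$. The Lefschetz theorem would then give $\psi^*F=0$.

The number is linear in each $A_i$ and takes rational values. Changing one $A_i$ at a time, we see that its sign is constant. The sign is positive when all the $A_i$ are close to the pull back of an ample class on $X$.

{\bf Step 3: $F$ is nef.}
Fix a very ample divisor $H$, and set $\deg E:=E\cdot H^{n-1}$. Since $a(F)=0$, Steps 1 and 2 show that the infimum of $a(E)/\deg E$ over all prime divisors is $0$. Assume that there is an irreducible curve $\Gamma$ with $F\cdot\Gamma<0$.

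Suppose first that the infimum is attained by $E$. Then $E$ is a positive multiple of $F$, so $\Gamma\subset E$. Cut $E$ with $n-3$ general hypersurfaces of large degree containing $\Gamma$. We obtain an irreducible surface $S\supset\Gamma$ with $F\cdot H\cdot S=F^2\cdot S=0$. By the Hodge index theorem on a resolution of $S$, the class $F$ is numerically trivial on $S$. This is a contradiction.

Hence there are distinct prime divisors $E_i$ such that
$$\frac{E_i}{\deg E_i}\longrightarrow\frac F{\deg F}.$$
Let $k_i$ be the multiplicity of $E_i$ along $\Gamma$. The leading term of the equation of $E_i$ is a nonzero section of $(\Sym^{k_i}\Omega^1_X\otimes\hol_X(E_i))|_\Gamma$. Choose $l>0$ such that $\Omega^1_X$ is a subbundle of a sum of copies of $\hol_X(lH)$. Then
$$E_i\cdot\Gamma+k_i\,l\,H\cdot\Gamma\geq0 .$$
So there is $c>0$ with $k_i\geq c\deg E_i$ for $i\gg0$.

For $i\neq j$ the effective cycle $E_i\cdot E_j$ has multiplicity at least $k_ik_j$ at the points of $\Gamma$. Its degree is at least this multiplicity. Therefore, for large $i\neq j$,
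$$\frac{E_i\cdot E_j\cdot H^{n-2}}{\deg E_i\,\deg E_j}\geq c^2 .$$
But the left hand side tends to $0$, because $F^2=0$.
\end{proof}

We now use the fundamental group. In the next proposition $g$ is arbitrary.

\begin{prop}\label{flat}
If $K_X=ny+\kappa F$ for some $\kappa$, then $K_X$ and $F$ are not both nef.
\end{prop}

\begin{proof}
Assume that both are nef, and set $L:=K_X/n$. For rational $t>\kappa/n$ the class $H_t:=y+tF$ is ample, and $nH_t-K_X$ is nef. Moreover
$$H_t^{n-1}=L^{n-1}+(n-1)\Big(t-\frac\kappa n\Big)\gamma,\qquad\text{where }\gamma:=L^{n-2}F .$$
So Lemma \ref{stable} applies to $\gamma$ and to the classes $H_t$ with $t\to\infty$. The $\gamma$-degree of a class $ay+bF$ is $a$.

{\bf Step 1: a subsheaf of corank one.}
Let $\sG\subset\Omega^1_X$ have rank $q$, with $c_1(\sG)=ay+bF$. Lemma \ref{slope}, applied to $nH_t$, gives
\begin{equation}\label{bound}
b+(n-1)ta\leq qnt .
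\end{equation}
Letting $t\to\infty$ we get $a\leq q+\frac q{n-1}$. As $a$ is an integer, it follows that
\begin{equation}\label{integer}
a\leq q\ \text{ if }q\leq n-2,\qquad a\leq n\ \text{ if }q=n-1 .
\end{equation}

Suppose that $a\leq n-1$ for all subsheaves of rank $n-1$. Since $\frac q{q+1}<\frac n{n+1}$ for $q<n$, the Higgs bundle $\Omega^1_X\oplus\hol_X$ is then $H_t$-stable for $t\gg0$. However
$$\Delta(\Omega^1_X\oplus\hol_X)\cdot H_t^{n-2}=(-ny^2+2n\kappa\,yF)\cdot H_t^{n-2}=2n\kappa-n(n-2)t .$$
As $n\geq3$, this is negative for $t\gg0$, contrary to Theorem \ref{simpson}.

Hence there is a subsheaf $\sG$ of rank $n-1$ with $c_1(\sG)=ny+bF$. Saturating $\sG$ does not decrease its $\gamma$-degree. So by (\ref{integer}) we may assume that $\sG$ is saturated, hence reflexive. Inequality (\ref{bound}) now reads $b\leq0$.

{\bf Step 2: the discriminant of $\sG\oplus\hol_X$ vanishes.}
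The Higgs sheaf $\sE:=\sG\oplus\hol_X$ has rank $n$ and $\gamma$-slope $1$. By (\ref{integer}) and Lemma \ref{stable} it is $H_t$-stable for $t\gg0$.

The quotient $\Omega^1_X/\sG$ is torsion free of rank one, and its first Chern class $(\kappa-b)F$ has square zero. So $\ch_2(\Omega^1_X/\sG)=-[Z]$, where $Z$ is an effective cycle of codimension two, possibly zero. Then $2\ch_2(\sE)=ny^2+2[Z]$, and
\begin{align*}
\Delta(\sE)\cdot H_t^{n-2}&=\big((ny+bF)^2-n^2y^2-2n[Z]\big)\cdot H_t^{n-2}\\
&=2nb-2n\,Z\cdot H_t^{n-2}\leq0 .
\end{align*}
Thus equality holds in Theorem \ref{simpson}.

{\bf Step 3: the representation.}
Let $S$ be a general surface as in Theorem \ref{simpson}. The Higgs bundle $\mathcal End(\sE|_S)$ comes from a semisimple representation of $\pi_1(S)\cong\pi_1(X)$.

Let $f\colon X\to C$ be the fibration of Proposition \ref{list} if $g\geq1$, and the map to a point if $g=0$. In both cases $\pi_1(X)\cong\pi_1(C)$. Hence $\mathcal End(\sE|_S)$ is the pull back of a Higgs bundle on $C$, and $\ad\theta(v)=0$ for every $v\in T_S$ with $df(v)=0$. Since $\dim S=2$, there is such a vector $v\neq0$ at every point of $S$.

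On the other hand, at a general point of $S$ the annihilator of $\sG$ is a line in $T_X$. This line is not tangent to $S$, because $S$ is general and $n\geq3$. So $\theta(v)$ is a nonzero nilpotent endomorphism, and $\ad\theta(v)\neq0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $g\geq1$. By Proposition \ref{list} the class $F$ is nef, and Proposition \ref{flat} excludes the alternative in which $K_X$ is nef. So we are in case (1).

Let $g=0$. If $K_X$ is not nef, we apply Proposition \ref{notnef}. If $K_X$ is nef, then $\alpha,\beta\leq0$. By Proposition \ref{list}, $n$ is even and
$$K_X=ny+2F\qquad\text{or}\qquad K_X=(n+2)y+\frac2nF .$$
The first possibility is excluded by Propositions \ref{Fnef} and \ref{flat}. In the second one $d\equiv\pm1\bmod n$ and $K_X^n=2(n+2)^{n-1}$, which is case (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
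Apply Theorem \ref{general} with $g=d=0$. Case (3) does not arise, and every vector bundle on $\PP^1$ is a sum of line bundles.
\end{proof}

\begin{rem}
The proofs use only a homotopy equivalence $X\to\PP(\sV)$ which preserves the rational Pontryagin classes. So Theorems \ref{main} and \ref{general} hold under this weaker assumption.
\end{rem}

\end{document}
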